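\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ch}{ch}
\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}

\begin{document}

\title[The P\'olya problem for sums of determinants]{On the P\'olya permanent problem for sums of determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\FF$ be a field whose characteristic is not two. We prove that $2^{\Omega(n)}$ determinants of $n\times n$ matrices of affine forms are needed to add up to the $n\times n$ permanent over $\FF$. This is optimal up to the constant in the exponent. If the determinants may have order $n^{2-\varepsilon}$, then $\exp(n^{\varepsilon-o(1)})$ of them are still needed. We also treat matrices with polynomial entries, and identities which hold only pointwise on a finite field. The same technique gives the lower bound $n^{\Omega(\sqrt n)}$ for homogeneous depth four circuits of bottom fan-in $\sqrt n$ which compute the permanent.
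\end{abstract}

\maketitle

\section{Introduction}

The permanent and the determinant of a matrix $A=(a_{uv})\in M_n(\FF)$ over a field $\FF$ are
$$
\per A=\sum_{\pi\in S_n}\prod_{u=1}^n a_{u\pi(u)},\qquad
\det A=\sum_{\pi\in S_n}\operatorname{sgn}(\pi)\prod_{u=1}^n a_{u\pi(u)}.
$$
They coincide in characteristic two. In every other characteristic the permanent is complete for Valiant's class VNP~\cite{valiant}, while the determinant is easy to compute. The attempts to obtain the first function from the second began with P\'olya~\cite{polya}, and they lead to the following two problems.

\begin{problem}\label{pr:one}
For which $m$ is there an affine map $\Phi:M_n(\FF)\to M_m(\FF)$ with $\per A=\det\Phi(A)$?
\end{problem}

\begin{problem}\label{pr:sum}
Given $m$, what is the least $k$ for which there are affine maps $\Phi_1,\dots,\Phi_k:M_n(\FF)\to M_m(\FF)$ with
\begin{equation}\label{eq:sum}
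\per A=\det\Phi_1(A)+\dots+\det\Phi_k(A)\,?
\end{equation}
\end{problem}

For Problem~\ref{pr:one} with $m=n\ge3$, Szeg\H{o}~\cite{szego} excluded changes of signs, and Marcus and Minc~\cite{mm} excluded all linear maps. Von zur Gathen~\cite{gathen} gave a linear lower bound on $m$. A quadratic bound is due to Mignon and Ressayre~\cite{mr} in characteristic zero, and to Cai, Chen and Li~\cite{ccl} in odd characteristic. Cubic bounds appear in two recent preprints, over $\CC$ in~\cite{openai} and in odd characteristic in~\cite{sheshadri}.

Over a finite field one can also compare the two functions by counting their zeros. In this way Dolinar, Guterman, Kuzma and Orel~\cite{dgko} excluded all bijections of $M_n(\FF)$, $n\ge 3$, when $|\FF|$ is odd and large in terms of $n$. The condition on the size of the field was removed in~\cite{bg}, and the distribution of the permanent was studied further in~\cite{hks,syz}.

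Problem~\ref{pr:sum} describes the way in which determinants are classically used when a single one is not enough. Perfect matchings of a bipartite graph of genus $g$ are counted by a combination of $4^g$ determinants with changed signs~\cite{gl,tesler}. The formulas of Ryser~\cite{ryser} and Glynn~\cite{glynn} have the form~\eqref{eq:sum} with diagonal matrices, $m=n$ and $k<2^n$.

Strong lower bounds on $k$ are known when the maps have one of these two special shapes. For changes of signs, $k$ is the Pfaffian number. It was bounded from below by Junchaya, Miranda and Lucchesi~\cite{jml}, and exponential bounds were proved by Pant and Singh~\cite{ps}. For diagonal matrices, the partial derivative method of Nisan and Wigderson~\cite{nw} gives a bound of the form $\exp(\Omega(n^2/m))$. We also mention the bounds of Bhargav, Dwivedi and Saxena~\cite{bds} for sums of branching programs, in which each program has subpolynomial size.

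For general affine maps we know of no earlier superpolynomial bound, even when $m=n$. There are two obstacles. The right side of~\eqref{eq:sum} is a single determinant of order $O(km^3)$, see~\cite{mv}, but through this conversion a polynomial bound in Problem~\ref{pr:one} gives at most a polynomial bound on $k$. Counting partial derivatives gives nothing, since the permanent and the determinant have equally many independent derivatives of each order.

In this paper we prove that~\eqref{eq:sum} forces
$$
k\ \ge\ \frac14\exp\Bigl(\frac{c\,n^2}{m\ln(2m/n)}\Bigr)
$$
with an absolute constant $c>0$, in every characteristic other than two. Thus the answer to Problem~\ref{pr:sum} is $2^{\Theta(n)}$ for $n\le m=O(n)$, and it is superpolynomial as long as $m=o(n^2/\ln^2n)$. Up to the logarithm in the exponent, the bound of Nisan and Wigderson for diagonal matrices holds for all matrices. Our theorem also covers nonlinear maps. For $m=n$ we obtain an exponential bound even if~\eqref{eq:sum} is only an equality of functions on a finite field, provided that the size of the field exceeds an absolute constant.

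The proof is a form of the method of shifted partial derivatives, which is due to Kayal~\cite{kayal} and to Gupta, Kamath, Kayal and Saptharishi~\cite{gkks}. The estimates of~\cite{gkks} apply equally to the permanent and to the determinant. We show that the method separates the two by an exponential factor. As an application we improve the bound $2^{\Omega(\sqrt n)}$ of~\cite{gkks} for depth four circuits computing the permanent to $n^{\Omega(\sqrt n)}$.

The results are stated in Section~\ref{sec:statement}. Section~\ref{sec:density} introduces the density of a homogeneous ideal. In Section~\ref{sec:code} we realize an error-correcting code as a permanent of linear size. Section~\ref{sec:bounds} bounds the density of an ideal of minors from above, and that of the ideal of the code from below. The two bounds are compared in Section~\ref{sec:proof}. Section~\ref{sec:appl} gives the applications to circuits, and Section~\ref{sec:remarks} discusses sharpness and extensions.

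\section{Preliminaries and statement of the main result}\label{sec:statement}

Throughout, $\FF$ is a field with $\ch\FF\ne2$, and $c_0=10^{-7}$. We make no attempt to optimize constants. A map $\Phi:M_n(\FF)\to M_m(\FF)$ has \emph{degree at most $b$}, where $b\ge1$ is an integer, if the entries of $\Phi(A)$ are given by polynomials of degree at most $b$ in the entries of $A$. These polynomials are otherwise arbitrary. Affine maps are the case $b=1$.

Except in Theorem~\ref{thm:finite}, we read~\eqref{eq:sum} as an identity of polynomials. This is the same as an equality of functions when $|\FF|>mb$. A comparison of degrees shows that the identity implies $mb\ge n$. A scalar can be absorbed into a row of $\Phi_i$, so~\eqref{eq:sum} includes all linear combinations of determinants.

\begin{theorem}\label{thm:main}
Let $\Phi_1,\dots,\Phi_k:M_n(\FF)\to M_m(\FF)$ be maps of degree at most $b$ which satisfy~\eqref{eq:sum}. Put $\sigma=b+mb/n$. Then
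$$
k\ \ge\ \frac14\exp\Bigl(\frac{c_0\,n}{\sigma\ln\sigma}\Bigr).
$$
\end{theorem}

\begin{corollary}\label{cor:affine}
Let $k(n,m)$, $m\ge n$, be the least number in Problem~\ref{pr:sum}. Then
$$
k(n,m)\ \ge\ \frac14\exp\Bigl(\frac{c_0\,n^2}{2m\ln(2m/n)}\Bigr).
$$
In particular, $k(n,m)=2^{\Theta(n)}$ if $m=O(n)$, and $k(n,m)\ge\exp(\Omega(n^\varepsilon/\ln n))$ if $m\le n^{2-\varepsilon}$ for a fixed $\varepsilon>0$.
\end{corollary}

In the next theorem the field may stay fixed while $n$ grows.

\begin{theorem}\label{thm:finite}
Let $\FF$ be a finite field of odd cardinality $q\ge10^7$. Suppose that affine maps $\Phi_1,\dots,\Phi_k:M_n(\FF)\to M_n(\FF)$ satisfy~\eqref{eq:sum} for every matrix $A\in M_n(\FF)$. Then $k\ge\frac14e^{c_0n}$.
\end{theorem}

The proofs are in Section~\ref{sec:proof}, and their idea is the following. We measure an ideal by its Hilbert series at a point $t=1-\delta$ close to $1$. This measure is subadditive. The derivatives of order $j$ of a determinant lie in the ideal of minors of order $m-j$, which has about $(m/j)^{2j}$ generators. These generators satisfy so many linear syzygies that the ideal behaves as if it had only about $(m\delta/j)^{2j}$ of them. On the other hand, a suitable restriction of the permanent has about $(n/j)^{2j}$ derivatives which are monomials far apart from each other. They behave like independent generators even when $\delta$ is nearly as small as $j/n$. The quotient of the two counts is a lower bound for $k$.

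For a square matrix $\Psi$ over a commutative ring we write $I_r(\Psi)$ for the ideal generated by its minors of order $r$. It is the whole ring if $r\le0$. We use one standard fact about these ideals, valid over every field.

\begin{lemma}[\cite{sturmfels}, see also~\cite{ht}]\label{lem:groebner}
Let $W=(w_{uv})$ be an $m\times m$ matrix of variables and let $1\le r\le m$. Order the monomials lexicographically, with $w_{11}>w_{12}>\dots>w_{1m}>w_{21}>\dots>w_{mm}$. Then the leading monomial of each nonzero element of $I_r(W)$ is divisible by a monomial
$$
w_{u_1v_1}\cdots w_{u_rv_r},\qquad u_1<\dots<u_r,\quad v_1<\dots<v_r .
$$
This monomial is the leading monomial of the minor with rows $u_1,\dots,u_r$ and columns $v_1,\dots,v_r$.
\end{lemma}

\section{The density of an ideal}\label{sec:density}

We work with graded rings $R$ of two kinds.
\begin{itemize}
\item In the \emph{polynomial case}, $R$ is a polynomial ring over $\FF$ in finitely many variables, each of which has a positive integer degree.
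\item In the \emph{truncated case}, $|\FF|=q$, all variables have degree one, and $R$ is the quotient of the polynomial ring by the $q$-th powers of the variables. Variables adjoined later are truncated in the same way.
\end{itemize}
The truncated case is needed only for Theorem~\ref{thm:finite}. In that case the $q$-th power of every linear form is zero, and the derivative of a $q$-th power is zero. So linear substitutions and partial derivatives are well defined on $R$.

Fix a real number $t$ with $0<t<1$. The \emph{density} of a homogeneous ideal $L\subseteq R$ is
$$
\mu(L)=\frac{\sum_{\ell\ge0}t^\ell\dim L_\ell}{\sum_{\ell\ge0}t^\ell\dim R_\ell}.
$$
A \emph{random monomial} is a nonzero monomial $M$ of $R$, chosen with probability proportional to $t^{\deg M}$. The exponents of the different variables in $M$ are independent. For a variable $v$ the probability that $v^a$ divides $M$ is
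\begin{equation}\label{eq:prob}
t^{a\deg v}\quad\text{or}\quad\frac{t^a-t^q}{1-t^q}\quad(0\le a\le q),
\end{equation}
in the polynomial and the truncated case, respectively.

\begin{lemma}\label{lem:basic}
The density has the following properties.
\begin{enumerate}
\item[(i)] If $L\subseteq L^{(1)}+\dots+L^{(k)}$, then $\mu(L)\le\mu(L^{(1)})+\dots+\mu(L^{(k)})$.
\item[(ii)] If $R'$ is obtained from $R$ by adjoining variables, then $\mu(LR')=\mu(L)$.
\item[(iii)] If $L$ is generated by monomials, then $\mu(L)$ is the probability that a random monomial lies in $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inequality in (i) holds for the dimensions in each degree. In (ii) the numerator and the denominator are multiplied by the same series. In (iii) the monomials of $L$ form a basis of $L$.
\end{proof}

The next lemma reduces the study of arbitrary matrices to the matrix of variables. In the truncated case we always take $b=1$.

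\begin{lemma}\label{lem:generic}
Let $\Psi$ be an $m\times m$ matrix with entries in $R_b$. Let $R'$ be obtained from $R$ by adjoining a matrix $W=(w_{uv})$ of new variables of degree $b$.
\begin{enumerate}
\item[(i)] Every partial derivative of order $j$ of $\det\Psi$ lies in $I_{m-j}(\Psi)$.
\item[(ii)] In the ring $R'$ we have $\dim (I_r(\Psi)R')_\ell\le\dim I_r(W)_\ell$ for all $r$ and $\ell$. Consequently, $\mu(I_r(\Psi))\le\mu(I_r(W))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A minor of order $r$ and its first derivatives are combinations of minors of order $r-1$ with coefficients in $R$. So a derivation maps $I_r(\Psi)$ into $I_{r-1}(\Psi)$.

(ii) The substitution $W\mapsto W+\Psi$ is a graded automorphism of $R'$. Hence $L=I_r(W+\Psi)$ has the same dimension as $I_r(W)$ in each degree. For $0\ne f\in R'$ let $f^*$ be the component of $f$ of lowest degree in the variables $w_{uv}$, and let $L^*$ be the span of all $f^*$ with $0\ne f\in L$. Filtering $L_\ell$ by the order in these variables gives $\dim L^*_\ell=\dim L_\ell$. The space $L^*$ is an ideal, because for a monomial $M$ the product $Mf^*$ is either zero or equal to $(Mf)^*$. A nonzero minor of $\Psi$ is the lowest component of the corresponding minor of $W+\Psi$. Therefore $I_r(\Psi)R'\subseteq L^*$. The last assertion follows from Lemma~\ref{lem:basic}(ii).
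\end{proof}

\section{A code inside the permanent}\label{sec:code}

This is the only section in which we use $\ch\FF\ne2$. The first lemma is a variant of the summation step in Valiant's completeness proof~\cite{valiant}. We need it for dense matrices and with a linear bound on the order, so we include a proof.

\begin{lemma}\label{lem:sum}
Let $M(\gamma)$, $\gamma\in\{0,1\}^N$, be matrices of order $\rho$ over a commutative $\FF$-algebra. Suppose that the rows are partitioned into groups $G_0,G_1,\dots,G_N$, where the rows in $G_0$ do not depend on $\gamma$, and for $i\ge1$ the group $G_i$ is nonempty and its rows depend only on $\gamma_i$. Then
$$
\sum_{\gamma}\per M(\gamma)=\per M'
$$
for a matrix $M'$ of order at most $6\rho$, each entry of which is a scalar or an entry of some $M(\gamma)$.
\end{lemma}

\begin{proof}
Attach an auxiliary variable to each column, and view the rows as linear forms in these variables. The permanent is the coefficient of the product of all auxiliary variables in the product of the rows. Conversely, this coefficient in a product of linear forms is a permanent whenever there are as many forms as variables.

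Summed over $\gamma$, the product of the rows splits into one factor for each group. A group $G_i$ with $i\ge1$ and $r$ rows contributes
$$
\ell_1\cdots\ell_r+\ell'_1\cdots\ell'_r,
$$
where $\ell_a$ and $\ell'_a$ are its rows for $\gamma_i=0$ and $\gamma_i=1$. Take new variables $d_1,\dots,d_r$ and put $d_{r+1}=d_1$. The displayed sum is the coefficient of $d_1\cdots d_r$ in
\begin{equation}\label{eq:cycle}
\prod_{a=1}^r\bigl(d_a\ell_a+d_{a+1}\ell'_a\bigr).
\end{equation}
Indeed, if one factor contributes its second term, then so must the cyclically next one.

Each factor of~\eqref{eq:cycle} has the form $p_1p_2+p_3p_4$ with linear forms $p_1,\dots,p_4$. Take four more variables $\eta_1,\dots,\eta_4$ for this factor. Then $p_1p_2+p_3p_4$ is the coefficient of $\eta_1\eta_2\eta_3\eta_4$ in
$$
\tfrac12(\eta_1+\eta_2+\eta_3-\eta_4)\,(\eta_1+\eta_2-\eta_3+\eta_4)\prod_{a=1}^4(\eta_a+p_a),
$$
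because the part in front of the product sign equals $\eta_1\eta_2+\eta_3\eta_4$ plus a combination of squares of variables.

We have replaced the $r$ rows of the group by $6r$ linear forms and introduced $5r$ variables. Doing this for every $i\ge1$ gives a square matrix $M'$ with the required properties.
\end{proof}

Let $s=2^h$ with $h\ge1$, and let $\Gamma=\ZZ_2^h\times\ZZ_2^h$, so $|\Gamma|=s^2$. Using the cyclic Gray code twice, choose $\omega_0,\omega_1,\dots,\omega_{2s}\in\Gamma$ such that
\begin{itemize}
\item $\omega_0=\omega_s=\omega_{2s}=0$;
\item $\omega_1,\dots,\omega_s$ run through $\ZZ_2^h\times0$, and $\omega_{s+1},\dots,\omega_{2s}$ run through $0\times\ZZ_2^h$;
\item $\omega_\tau$ differs from $\omega_{\tau-1}$ in exactly one coordinate, which we denote by $i(\tau)$.
\end{itemize}
Introduce variables $x_\gamma$ for $\gamma\in\Gamma$, and $y_{\tau,\epsilon}$ for $1\le\tau\le2s$ and $\epsilon\in\ZZ_2$. With the standard scalar product on $\Gamma$, put
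$$
Y_\gamma=\prod_{\tau=1}^{2s}y_{\tau,\langle\gamma,\omega_\tau\rangle},\qquad
g_s=\sum_{\gamma\in\Gamma}x_\gamma Y_\gamma .
$$
So $Y_\gamma$ records two words of the Hadamard code, and $g_s$ is a form of degree $2s+1$. A nonzero linear functional on $\ZZ_2^h$ takes the value $1$ exactly $s/2$ times. Hence
\begin{equation}\label{eq:distance}
\deg\operatorname{lcm}(Y_\gamma,Y_{\gamma'})\ge2s+s/2\qquad(\gamma\ne\gamma').
\end{equation}

\begin{lemma}\label{lem:block}
There is a matrix $B_s$ of order $48s$, whose entries are scalars and variables, such that $\per B_s=g_s$.
\end{lemma}

\begin{proof}
For $\gamma=(\alpha,\beta)\in\Gamma$ we define a weighted acyclic digraph, on a vertex set which does not depend on $\gamma$. There are vertices $P_a$ and $P'_a$ for every binary word $a$ of length at most $h$. There are vertices $T_{\tau,\epsilon}$ for $1\le\tau<2s$ and $\epsilon\in\ZZ_2$, and one more vertex $T_{2s,0}$, the sink. The source is $P_\emptyset$, and we also write $T_{0,0}$ for $P'_\emptyset$. The number of vertices is $8s-3$. The arcs are as follows.
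\begin{itemize}
\item If $a$ has length $i-1<h$, an arc of weight $1$ leads from $P_a$ to $P_{a\alpha_i}$.
\item If $a$ and $a'$ have length $h$, an arc of weight $x_{(a,a')}$ leads from $P_a$ to $P'_{a'}$.
\item If $a$ has length $i-1<h$, an arc of weight $1$ leads from $P'_{a\beta_i}$ to $P'_a$.
\item An arc of weight $y_{\tau,\epsilon'}$ leads from $T_{\tau-1,\epsilon}$ to $T_{\tau,\epsilon'}$, where $\epsilon'=\epsilon+\gamma_{i(\tau)}$, whenever both vertices exist.
\end{itemize}
There is exactly one path from the source to the sink. It passes through $P_\alpha$, $P'_\beta$ and all $T_{\tau,\langle\gamma,\omega_\tau\rangle}$, and the product of its weights is $x_\gamma Y_\gamma$.

Let $M(\gamma)$ have a row for each vertex except the sink and a column for each vertex except the source. Its entry at $(u,v)$ is $1$ if $u=v$, the weight of the arc from $u$ to $v$ if there is one, and $0$ otherwise. As the digraph is acyclic, a nonzero term of the permanent consists of a path from the source to the sink and of the entries $(v,v)$ for the remaining vertices. Thus $\per M(\gamma)=x_\gamma Y_\gamma$.

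The arcs leaving a given vertex depend on at most one coordinate of $\gamma$, and every coordinate occurs. Lemma~\ref{lem:sum} gives a matrix of order at most $6(8s-4)$ with permanent $g_s$. Its direct sum with an identity matrix is $B_s$.
\end{proof}

\section{Upper and lower bounds}\label{sec:bounds}

Both lemmas of this section hold in the polynomial and in the truncated case. A count of generators would bound the density of $I_{m-j}(\Psi)$ by $t^{b(m-j)}\binom mj^2$. The first lemma gains a factor $\delta$ for each omitted row and each omitted column.

\begin{lemma}\label{lem:upper}
Let $\Psi$ be an $m\times m$ matrix with entries in $R_b$ and let $j\ge1$. Put $\delta=1-t^b$ in the polynomial case, and $\delta=(1-t)/(1-t^q)$ in the truncated case. Then
$$
\mu\bigl(I_{m-j}(\Psi)\bigr)\le t^{b(m-j)}\Bigl(e\max\Bigl\{1,\frac{m\delta}{j}\Bigr\}\Bigr)^{2j}.
$$
\end{lemma}

\begin{proof}
If $j\ge m$, the right side exceeds $1$. So let $r=m-j\ge1$. By Lemma~\ref{lem:generic} it suffices to bound the density of $I_r(W)$ in $R'$. By~\eqref{eq:prob}, $\delta$ is the probability that a given variable $w_{uv}$ is absent from a random monomial.

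Let $U=\{u_1<\dots<u_r\}$ and $V=\{v_1<\dots<v_r\}$ be sets of rows and columns, and put $u_0=v_0=0$. Write $\Delta_{U,V}$ for the corresponding minor of $W$ and $D_{U,V}=w_{u_1v_1}\cdots w_{u_rv_r}$ for its leading monomial. Define a set of variables
$$
H_{U,V}=\bigcup_{i=1}^r\Bigl(\{w_{uv_i}:u_{i-1}<u<u_i\}\cup\{w_{u_iv}:v_{i-1}<v<v_i\}\Bigr).
$$
The variables of the first kind lie in distinct rows outside $U$. Those of the second kind lie in rows of $U$ and in distinct columns. Hence
\begin{equation}\label{eq:holes}
|H_{U,V}|=(u_r-r)+(v_r-r).
\end{equation}

\smallskip\noindent\textbf{Step 1.} We claim that $I_r(W)$ is spanned over $\FF$ by the products $M\Delta_{U,V}$, where the monomial $M$ contains no variable from $H_{U,V}$.

It is enough to prove this in the polynomial ring on the variables $w_{uv}$, since the claim is preserved by adjoining variables and by passing to a quotient. Let $M_0$ be the leading monomial of a nonzero element of $I_r(W)$. By Lemma~\ref{lem:groebner} some $D_{U,V}$ divides $M_0$. Choose such a pair $(U,V)$ with the least value of $\sum_i(u_i+v_i)$. If $w_{uv_i}$ divided $M_0$ for some $u$ with $u_{i-1}<u<u_i$, we could replace $u_i$ by $u$ and decrease this value. The same applies to columns. So $M=M_0/D_{U,V}$ contains no variable from $H_{U,V}$, and $M_0$ is the leading monomial of $M\Delta_{U,V}$. Subtracting a multiple of this product and using induction on the leading monomial proves the claim.

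\smallskip\noindent\textbf{Step 2.} The minors have degree $br$, and a random monomial avoids $H_{U,V}$ with probability $\delta^{|H_{U,V}|}$. Step~1 and~\eqref{eq:holes} give
$$
\mu(I_r(W))\le t^{br}\sum_{U,V}\delta^{|H_{U,V}|}=t^{br}\Bigl(\sum_U\delta^{u_r-r}\Bigr)^2 .
$$
The number $a=u_r-r$ lies between $0$ and $j$, and it is attained by $\binom{r-1+a}{a}\le m^a/a!$ sets $U$. With $\kappa=\max\{1,m\delta/j\}$ we obtain
$$
\sum_U\delta^{u_r-r}\le\sum_{a=0}^j\frac{(m\delta)^a}{a!}\le\kappa^j\sum_{a=0}^j\frac{j^a}{a!}\le(e\kappa)^j .\qedhere
$$
\end{proof}

For the code the count of generators is correct up to a factor of two. The use of pairwise distant monomials to bound shifted derivatives from below comes from~\cite{kss,flms,cm}.

\begin{lemma}\label{lem:lower}
Let $t=s^{-4/s}$, and let $R$ contain the variables $y_{\tau,\epsilon}$, each of degree one. Let $p$ be the probability that a given one of them divides a random monomial. Then the ideal $J$ generated by the monomials $Y_\gamma$, $\gamma\in\Gamma$, satisfies
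$$
\mu(J)\ge\tfrac12s^2p^{2s}.
$$
\end{lemma}

\begin{proof}
By~\eqref{eq:prob} we have $p\le t$, so $p^{s/2}\le s^{-2}$. The monomials $Y_\gamma$ are squarefree. Each of them divides a random monomial with probability $p^{2s}$, and by~\eqref{eq:distance} any two of them do so with probability at most $p^{2s}s^{-2}$. The Bonferroni inequality and Lemma~\ref{lem:basic}(iii) yield
$$
\mu(J)\ge s^2p^{2s}-\binom{s^2}{2}p^{2s}s^{-2}\ge\tfrac12s^2p^{2s}.\qedhere
$$
\end{proof}

\section{Proof of the main result}\label{sec:proof}

We first compare the two bounds for an arbitrary value of $s$.

\begin{lemma}\label{lem:key}
Under the assumptions of Theorem~\ref{thm:main} put $\lambda=mb/n$. Let $s\ge2$ be a power of two and let $j=\lfloor n/(48s)\rfloor$. Then
\begin{equation}\label{eq:key}
k\ \ge\ \Bigl(\frac{s^{1-2b/s}}{1500\,\lambda\ln s}\Bigr)^{2j}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $j\ge1$, and then $j\ge n/(96s)$. Take $j$ copies $B^{(1)},\dots,B^{(j)}$ of the matrix $B_s$ from Lemma~\ref{lem:block}, in disjoint sets of variables. We mark the corresponding copies of $x_\gamma$, $Y_\gamma$, $g_s$ and $J$ by the same superscripts. Substitute for $A$ in~\eqref{eq:sum} the direct sum of these matrices and an identity matrix. The left side becomes $g^{(1)}\cdots g^{(j)}$, a form of degree $j(2s+1)\le n\le mb$.

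The entries of the matrices on the right side still have degree at most $b$. Homogenize each of them to degree $b$ with a new variable $z$. In the polynomial ring $R$ on all these variables, each of degree one, we get
$$
z^{mb-j(2s+1)}g^{(1)}\cdots g^{(j)}=\det\Psi_1+\dots+\det\Psi_k,
$$
where the entries of each $\Psi_i$ lie in $R_b$. Differentiate with respect to $x^{(1)}_{\gamma_1},\dots,x^{(j)}_{\gamma_j}$, for arbitrary $\gamma_1,\dots,\gamma_j\in\Gamma$. On the left side this replaces every $g^{(i)}$ by $Y^{(i)}_{\gamma_i}$. By Lemma~\ref{lem:generic}(i),
\begin{equation}\label{eq:inclusion}
z^{mb-j(2s+1)}J^{(1)}\cdots J^{(j)}\subseteq I_{m-j}(\Psi_1)+\dots+I_{m-j}(\Psi_k).
\end{equation}

Let $t=s^{-4/s}$. The left side of~\eqref{eq:inclusion} is a product of monomial ideals in disjoint sets of variables. By independence and Lemma~\ref{lem:lower}, with $p=t$, its density is at least
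$$
t^{mb-j(2s+1)}\bigl(\tfrac12s^2t^{2s}\bigr)^j\ge t^{mb}\bigl(\tfrac12s^2\bigr)^j .
$$
For the right side we have $\delta=1-t^b\le4b(\ln s)/s$, and therefore $m\delta/j\le384\lambda\ln s$. The last number exceeds $1$, since $\lambda\ge1$. By Lemmas~\ref{lem:basic}(i) and~\ref{lem:upper},
$$
t^{mb}\bigl(\tfrac12s^2\bigr)^j\le k\,t^{b(m-j)}(384\,e\lambda\ln s)^{2j}.
$$
As $t^b=s^{-4b/s}$ and $384\sqrt2\,e<1500$, this gives~\eqref{eq:key}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $\sigma=b+\lambda\ge2$. Let $s$ be the power of two with
$$
2^{17}\sigma\ln\sigma\le s<2^{18}\sigma\ln\sigma .
$$
Since $\ln(2^{17}\sigma\ln\sigma)\le19\ln\sigma$ and $x/\ln x$ increases for $x\ge e$, we have $s/\ln s\ge2^{17}\sigma/19>6000\sigma$. Hence $s^{-2b/s}\ge e^{-1/3000}>1/2$, and the base in~\eqref{eq:key} is at least $2$. So
$$
k\ge4^{\lfloor n/(48s)\rfloor}\ge\frac14\exp\Bigl(\frac{\ln4}{48\cdot2^{18}}\cdot\frac{n}{\sigma\ln\sigma}\Bigr),
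$$
and $\ln4/(48\cdot2^{18})>c_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:affine}]
For $b=1$ we have $2\le\sigma\le2m/n$, which gives the lower bounds. The upper bound $k(n,m)\le2^{n-1}$ is recalled in Example~\ref{ex:glynn}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Put $s=2^{17}$ and $j=\lfloor n/(48s)\rfloor$, so that $q\ge49s$. It suffices to show that $k\ge4^j$, and we may assume that $j\ge1$.

\smallskip\noindent\textbf{Step 1.} The polynomial $\per A-\sum_i\det\Phi_i(A)$ has degree at most $n$ and vanishes on $M_n(\FF)$. So it reduces to zero under the rules $a_{uv}^q\mapsto a_{uv}$. The reduction fixes every monomial whose exponents are less than $q$, and lowers the degree of every other monomial. Hence no monomial of degree $n$ with all exponents less than $q$ occurs in this polynomial. If $\Lambda_i$ is the linear part of $\Phi_i$, this means that
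\begin{equation}\label{eq:frobenius}
\per A\equiv\sum_{i=1}^k\det\Lambda_i(A)\quad\text{modulo the ideal generated by all } a_{uv}^q .
\end{equation}

\smallskip\noindent\textbf{Step 2.} Take $B^{(1)},\dots,B^{(j)}$ as before, and multiply every scalar entry of $B^{(i)}$ by a new variable $z_i$. The resulting matrix has linear entries, and its permanent is $z_i^{46s-1}g^{(i)}$. Substitute into~\eqref{eq:frobenius} the direct sum of these matrices and a diagonal matrix of $r=n-48sj<48s$ new variables $z'_1,\dots,z'_r$. In the truncated ring $R$ on all these variables we obtain
$$
Z\,g^{(1)}\cdots g^{(j)}=\sum_{i=1}^k\det\Psi_i,\qquad Z=(z_1\cdots z_j)^{46s-1}z'_1\cdots z'_r,
$$
where each $\Psi_i$ is a matrix of linear forms. Differentiation gives
\begin{equation}\label{eq:inclusion2}
Z\,J^{(1)}\cdots J^{(j)}\subseteq I_{n-j}(\Psi_1)+\dots+I_{n-j}(\Psi_k).
\end{equation}

\smallskip\noindent\textbf{Step 3.} Let $t=s^{-4/s}$. If $a\le48s$, then $t^{q-a}\le t^s=s^{-4}$. So by~\eqref{eq:prob} the $a$-th power of a variable divides a random monomial with probability at least $t^a(1-s^{-4})$. Note that $\deg Z+2sj=n-j$ and $j+r+2sj\le51sj$. By Lemma~\ref{lem:lower}, the left side of~\eqref{eq:inclusion2} has density at least
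$$
t^{n-j}(1-s^{-4})^{51sj}\bigl(\tfrac12s^2\bigr)^j\ge t^{n-j}\bigl(\tfrac14s^2\bigr)^j .
$$
On the right side $\delta=(1-t)/(1-t^q)\le8(\ln s)/s$, and so $n\delta/j\le768\ln s$. Lemmas~\ref{lem:basic}(i) and~\ref{lem:upper} now give
$$
k\ge\Bigl(\frac{s}{1536\,e\ln s}\Bigr)^{2j}\ge4^j .\qedhere
$$
\end{proof}

\section{Applications}\label{sec:appl}

An \emph{algebraic branching program} is an acyclic digraph with a source and a sink, whose arcs are labelled by affine forms. It computes the sum, over the paths from the source to the sink, of the products of the labels. A program with $m$ vertices computes the determinant of a matrix of affine forms of order at most $m$, see~\cite{valiant}. So Corollary~\ref{cor:affine} has the following consequence, in which the programs need not be layered, homogeneous or multilinear.

\begin{corollary}
Fix $0<\varepsilon\le1$. If the permanent of order $n$ is a sum of $k$ algebraic branching programs, each with at most $n^{2-\varepsilon}$ vertices, then $k\ge\exp(\Omega(n^\varepsilon/\ln n))$.
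\end{corollary}

Our second application uses nonlinear maps. A homogeneous circuit of depth four for the permanent, with top fan-in $k$ and bottom fan-in at most $b$, gives an identity
\begin{equation}\label{eq:depth4}
\per A=\sum_{i=1}^k\prod_lQ_{il}(A),\qquad\deg Q_{il}\le b,\quad\sum_l\deg Q_{il}\le n .
\end{equation}
It was proved in~\cite{gkks} that $k\ge2^{\Omega(n/b)}$. The case $b\approx\sqrt n$ is the critical one: by the depth reduction of Tavenas~\cite{tavenas}, a bound $n^{\omega(\sqrt n)}$ would imply that the permanent has no arithmetic circuits of polynomial size. Bounds at this threshold were obtained for the Nisan--Wigderson polynomials in~\cite{kss} and for iterated matrix multiplication in~\cite{flms}. The next theorem reaches it for the permanent itself.

\begin{theorem}
There is an absolute constant $b_0$ such that, for $b_0\le b\le n$, the identity~\eqref{eq:depth4} implies
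$$
k\ge b^{\lfloor n/(768b)\rfloor}.
$$
In particular, $k\ge n^{\Omega(\sqrt n)}$ if $b=\Theta(\sqrt n)$.
\end{theorem}

\begin{proof}
In each product, merge two factors of degree at most $b/2$ for as long as this is possible. At most one such factor remains, so the product has at most $m=\lfloor2n/b\rfloor+1$ factors, all of degree at most $b$. It is therefore the determinant of a diagonal matrix of order $m$, and $\lambda=mb/n\le3$. Let $s$ be the power of two with $8b\le s<16b$. The base in~\eqref{eq:key} is at least $s^{3/4}/(4500\ln s)$, which exceeds $s^{1/2}$ if $b_0$ is large enough. Hence $k\ge s^{\lfloor n/(48s)\rfloor}\ge b^{\lfloor n/(768b)\rfloor}$.
\end{proof}

\section{Examples and Remarks}\label{sec:remarks}

\begin{example}\label{ex:glynn}
Glynn's formula~\cite{glynn} reads
$$
\per A=2^{1-n}\sum_{\substack{\epsilon\in\{\pm1\}^n\\ \epsilon_1=1}}\epsilon_1\cdots\epsilon_n\prod_{v=1}^n\Bigl(\sum_{u=1}^n\epsilon_ua_{uv}\Bigr).
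$$
Every term is the determinant of a diagonal matrix of linear forms, so $k(n,m)\le2^{n-1}$ for all $m\ge n$. By Corollary~\ref{cor:affine}, the use of arbitrary matrices of order $O(n)$ can change only the constant in the exponent. The same example shows that Theorem~\ref{thm:finite} is sharp in this sense.
\end{example}

\begin{example}
In characteristic two the identity map satisfies~\eqref{eq:sum} with $k=1$. Over every field so does the map $A\mapsto I_{n-1}\oplus(\per A)$ considered in~\cite{dgko}, which has degree $n$. Theorem~\ref{thm:main} shows that this degree is almost necessary: if polynomially many maps $M_n(\FF)\to M_n(\FF)$ satisfy~\eqref{eq:sum}, then one of them has degree $\Omega(n/\ln^2n)$.
\end{example}

\begin{remark}
Theorem~\ref{thm:main} remains true if $\FF$ is algebraically closed and the permanent only lies in the Zariski closure of the set of sums in~\eqref{eq:sum}. To see this, apply the substitution, the homogenization and the differentiations from the proof of Lemma~\ref{lem:key} to an arbitrary polynomial $f$ of degree at most $mb$. Let $L(f)\subseteq R'$ be the ideal generated by the resulting derivatives. If $f$ is a sum of $k$ determinants as in the theorem, then Lemma~\ref{lem:generic} gives
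$$
\dim L(f)_\ell\le k\dim I_{m-j}(W)_\ell\qquad(\ell\ge0).
$$
The left side is the rank of a matrix which depends linearly on $f$. So these inequalities hold on the closure, and the rest of the proof is unchanged.
\end{remark}

\begin{remark}
Our bound becomes trivial when $m$ reaches the order $n^2/\ln n$. In particular, for $k=1$ it does not improve the results quoted for Problem~\ref{pr:one}. This is close to the limit of the method. Efremenko, Landsberg, Schenck and Weyman~\cite{elsw} proved that over $\CC$ the dimensions of the spaces of shifted partial derivatives cannot separate the padded permanent from even one determinant of order $m>2n^2+2n$. Lemma~\ref{lem:key} shows that their barrier is tight up to a logarithmic factor. A superpolynomial bound on $k(n,m)$ for every polynomial $m=m(n)$ would prove Valiant's conjecture that the least $m$ in Problem~\ref{pr:one} is not polynomially bounded.
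\end{remark}

\begin{remark}
Theorem~\ref{thm:main} holds over every field of odd characteristic, including the field with three elements. The assumption $q\ge10^7$ is used only for the pointwise statement of Theorem~\ref{thm:finite}. We do not know whether that statement holds for all odd $q$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{bds} C. S. Bhargav, P. Dwivedi, N. Saxena, \emph{Lower bounds for the sum of small-size algebraic branching programs}, Proc. TAMC 2024.

\bibitem{bg} M. V. Budrevich, A. E. Guterman, \emph{Permanent has less zeros than determinant over finite fields}, Contemp. Math. 579 (2012), 33--42.

\bibitem{ccl} J.-Y. Cai, X. Chen, D. Li, \emph{Quadratic lower bound for permanent vs.\ determinant in any characteristic}, Comput. Complexity 19 (2010), 37--56.

\bibitem{cm} S. Chillara, P. Mukhopadhyay, \emph{Depth-4 lower bounds, determinantal complexity: a unified approach}, Proc. STACS 2014, 239--250.

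\bibitem{dgko} G. Dolinar, A. E. Guterman, B. Kuzma, M. Orel, \emph{On the Polya permanent problem over finite fields}, European J. Combin. 32 (2011), 116--132; arXiv:1003.1984.

\bibitem{elsw} K. Efremenko, J. M. Landsberg, H. Schenck, J. Weyman, \emph{The method of shifted partial derivatives cannot separate the permanent from the determinant}, Math. Comp. 87 (2018), 2037--2045.

\bibitem{flms} H. Fournier, N. Limaye, G. Malod, S. Srinivasan, \emph{Lower bounds for depth-4 formulas computing iterated matrix multiplication}, SIAM J. Comput. 44 (2015), 1173--1201.

\bibitem{gl} A. Galluccio, M. Loebl, \emph{On the theory of Pfaffian orientations. I. Perfect matchings and permanents}, Electron. J. Combin. 6 (1999), R6.

\bibitem{gathen} J. von zur Gathen, \emph{Permanent and determinant}, Linear Algebra Appl. 96 (1987), 87--100.

\bibitem{glynn} D. G. Glynn, \emph{The permanent of a square matrix}, European J. Combin. 31 (2010), 1887--1891.

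\bibitem{gkks} A. Gupta, P. Kamath, N. Kayal, R. Saptharishi, \emph{Approaching the chasm at depth four}, J. ACM 61 (2014), Art. 33.

\bibitem{ht} J. Herzog, N. V. Trung, \emph{Gr\"obner bases and multiplicity of determinantal and Pfaffian ideals}, Adv. Math. 96 (1992), 1--37.

\bibitem{hks} Z. Hunter, M. Kwan, L. Sauermann, \emph{Permanents of random matrices over finite fields}, arXiv:2603.15856.

\bibitem{jml} E. Junchaya, A. A. A. Miranda, C. L. Lucchesi, \emph{Lower bounds for the Pfaffian number of graphs}, arXiv:2603.00334.

\bibitem{kayal} N. Kayal, \emph{An exponential lower bound for the sum of powers of bounded degree polynomials}, ECCC Report TR12-081, 2012.

\bibitem{kss} N. Kayal, C. Saha, R. Saptharishi, \emph{A super-polynomial lower bound for regular arithmetic formulas}, Proc. STOC 2014, 146--153.

\bibitem{mv} M. Mahajan, V. Vinay, \emph{Determinant: combinatorics, algorithms, and complexity}, Chicago J. Theoret. Comput. Sci. (1997), Art. 5.

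\bibitem{mm} M. Marcus, H. Minc, \emph{On the relation between the determinant and the permanent}, Illinois J. Math. 5 (1961), 376--381.

\bibitem{mr} T. Mignon, N. Ressayre, \emph{A quadratic bound for the determinant and permanent problem}, Int. Math. Res. Not. 2004, no. 79, 4241--4253.

\bibitem{nw} N. Nisan, A. Wigderson, \emph{Lower bounds on arithmetic circuits via partial derivatives}, Comput. Complexity 6 (1996/97), 217--234.

\bibitem{openai} OpenAI, \emph{A cubic lower bound for border determinantal complexity of the permanent}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{ps} P. Pant, R. Singh, \emph{Exponential lower bounds for the Pfaffian number of graphs}, arXiv:2605.21077.

\bibitem{polya} G. P\'olya, \emph{Aufgabe 424}, Arch. Math. Phys. (3) 20 (1913), 271.

\bibitem{ryser} H. J. Ryser, \emph{Combinatorial Mathematics}, Carus Math. Monographs 14, 1963.

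\bibitem{sheshadri} K. Sheshadri, \emph{Cubic lower bounds for the permanent in odd characteristic, for Pfaffian representations, and for polynomial entries}, arXiv:2610.40484.

\bibitem{sturmfels} B. Sturmfels, \emph{Gr\"obner bases and Stanley decompositions of determinantal rings}, Math. Z. 205 (1990), 137--144.

\bibitem{syz} S. Sun, Y. Yang, J. Zeng, \emph{Asymptotic uniformity of permanents of random matrices over finite fields of odd characteristic}, arXiv:2608.06391.

\bibitem{szego} G. Szeg\H{o}, \emph{L\"osung zu 424}, Arch. Math. Phys. (3) 21 (1913), 291--292.

\bibitem{tavenas} S. Tavenas, \emph{Improved bounds for reduction to depth 4 and depth 3}, Inform. and Comput. 240 (2015), 2--11.

\bibitem{tesler} G. Tesler, \emph{Matchings in graphs on non-orientable surfaces}, J. Combin. Theory Ser. B 78 (2000), 198--231.

\bibitem{valiant} L. G. Valiant, \emph{Completeness classes in algebra}, Proc. STOC 1979, 249--261.

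\end{thebibliography}

\end{document}
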